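\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem*{examples}{Examples}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Local Geometry of Singular Real Analytic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the classification of isolated real surface singularities by cones and horns to dimension three. For a real analytic, or closed subanalytic, set $V$ of dimension at most three with isolated singularities and with its intrinsic metric, we show:
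\begin{enumerate}
\item Near each point, $V$ is quasi-isometric to a union of explicit models. A three-dimensional model is given by a closed surface cut into blocks and tubes, with two rational weights on each block.
\item After three elementary reductions these data are a complete invariant, and all such data are realized by semialgebraic sets.
\item Two quasi-isometric germs are quasi-isometric by a subanalytic map preserving the extrinsic distance to the singular point.
\item The weights give the order of the area of the link. Unlike the length of the link of a surface, it can contain a logarithm.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction}

The intrinsic metric of a real analytic surface near an isolated singular point is known up to bounded distortion. By Grieser \cite[Theorem 1.1]{Gr} and Birbrair \cite{Bi1}, a neighborhood of the point is a union of cones and horns, and the list of their exponents is a complete invariant. The purpose of this paper is to obtain such a classification in dimension three.

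Let $V\subset\R^N$ be a closed subanalytic set containing $0$. We assume that, near $0$, the components of $V\setminus 0$ are $C^1$ submanifolds of dimension at most three. Their closures are the {\em branches} of $V$. We give $V$ the intrinsic distance induced by the Euclidean metric; any other continuous Riemannian metric on $\R^N$ gives a comparable distance near $0$. As in \cite{Gr}, a {\em quasi-isometry} is a bi-Lipschitz homeomorphism. Quasi-isometries of germs are required to preserve the base point. We write $f\lesssim g$ if $f\le Cg$ with $C$ independent of the variables, and $f\approx g$ if $f\lesssim g\lesssim f$. We put $S^1=\R/\Z$.

The $\gamma$-horn, $\gamma\ge1$, is $(0,\eps)\times S^1$ with the metric $dr^2+r^{2\gamma}d\theta^2$, completed by a tip at $r=0$. In dimension three the circle is replaced by a surface. Different parts of this surface may shrink at different rates, and one part may shrink at two rates in two directions. The following data record this.

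\begin{dfn}\label{dws}
A {\em weighted surface} $\cS$ is a closed connected surface $\Sigma$, not necessarily orientable, with finitely many disjoint closed annuli, called {\em tubes}. The closures $\Sigma_v$ of the components of their complement are called {\em blocks}. Each block carries rational {\em weights} $1\le\sigma_v\le\omega_v$; it is {\em thick} if $\sigma_v=\omega_v$ and {\em thin} otherwise. We require:
\begin{enumerate}
\item[(W1)] A thin block is an annulus, a torus or a Klein bottle.
\item[(W2)] The two ends of a tube lie on blocks with different $\sigma$.
\end{enumerate}
An {\em isomorphism} of weighted surfaces is a homeomorphism taking blocks to blocks with the same weights.
\end{dfn}

The {\em slope} of a tube joining $\Sigma_u$ and $\Sigma_v$ is $b=(\omega_v-\omega_u)/(\sigma_v-\sigma_u)$. For small $r>0$ we define a metric $g_r$ on $\Sigma$ piece by piece.
\begin{itemize}
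\item On a thick block, $g_r=r^{2\sigma_v}g_v$ for a fixed piecewise flat metric $g_v$.
\item On a thin block, $g_r=r^{2\sigma_v}dt^2+r^{2\omega_v}d\theta^2$ with $(t,\theta)\in[0,1]\times S^1$. For a torus or Klein bottle the ends are identified by $\theta\mapsto\pm\theta$.
\item On a tube joining $\Sigma_u$ and $\Sigma_v$, where $\sigma_u<\sigma_v$,
\begin{equation}\label{eqtube}
g_r=ds^2+w^2d\theta^2,\qquad r^{\sigma_v}\le s\le r^{\sigma_u},\qquad
w=r^{\omega_v}\left(s/r^{\sigma_v}\right)^b .
\end{equation}
\end{itemize}
The width $w$ is the monomial that equals $r^{\omega_v}$ at one end and $r^{\omega_u}$ at the other. Hence $w\le s\le r$, and $\partial w/\partial s$ and $\partial w/\partial r$ are bounded. The pieces are attached by fixed piecewise linear maps, and we identify a tube with $[0,1]\times S^1$ by $s=(1-t)r^{\sigma_v}+tr^{\sigma_u}$.

The {\em model} $M(\cS)$ is $(0,\eps)\times\Sigma$ with the length metric given by $dr^2+g_r$, completed by a tip. Since $\partial s/\partial r$ is bounded at fixed $t$, it is immaterial whether $s$ or $t$ is used as a coordinate in this expression. The other choices do not matter either (Section \ref{secbasic}).

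Call a block a {\em peak} if its $\sigma$ exceeds that of every block joined to it by a tube. We say that $\cS$ is {\em reduced} if no block is of one of the following kinds:
\begin{enumerate}
\item[(R1)] an annulus whose two tubes have equal slopes, one leading to a larger and one to a smaller $\sigma$;
\item[(R2)] an annulus which is a peak and whose two tubes have slope $0$;
\item[(R3)] a disc which is a peak and whose tube has slope $1$.
\end{enumerate}

\begin{theorem}\label{tnormal}
The germ $(V,0)$ is quasi-isometric to a finite union, glued at the tips, of segments, horns with rational exponents, and models $M(\cS)$ with $\cS$ reduced. The quasi-isometry can be chosen subanalytic and such that it takes $|x|$ to $r$.
\end{theorem}

The models in this theorem are unique, and all of them are needed.

\begin{theorem}\label{tclass}
\begin{enumerate}
\item[(i)] If $\cS$ and $\cS'$ are reduced, then the germs $M(\cS)$ and $M(\cS')$ are quasi-isometric if and only if $\cS$ and $\cS'$ are isomorphic.
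\item[(ii)] Every $M(\cS)$ is quasi-isometric to the germ at $0$ of a closed semialgebraic set which is a $C^1$ manifold off $0$.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cclass}
The number of one-dimensional branches, the exponents of the two-dimensional branches and the reduced weighted surfaces of the three-dimensional branches form a complete quasi-isometry invariant of $(V,0)$. If two such germs are quasi-isometric, then there is a subanalytic quasi-isometry between them which preserves $|x|$.
\end{cor}

\begin{examples}
Let $m\le n$ be positive integers. For
$$\{(x,y,z)\in\R^2\times\R^2\times\R:\ |x|=z^m,\ |y|=z^n,\ z\ge0\}$$
the reduced weighted surface is a single torus with weights $(m,n)$.

For $m<n$, take the germ in $\R^4$ whose section at height $z>0$ is the ellipsoid with semiaxes $z^m,z^n,z^n$. At distance $s$ from a pole, the parallels have length $\approx\min(s,z^n(s/z^m)^{1/2})$. So the reduced weighted surface consists of an annulus with weights $(m,n)$, joined by tubes of slope $1/2$ to two discs with weights $(2n-m,2n-m)$.
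\end{examples}

For a branch $K$ let $K_r=K\cap\{|x|=r\}$ be its {\em link}. If $K$ is a surface, the leading term of the length of $K_r$ contains no logarithm \cite[Theorem 1.3]{Gr}. The weights tell exactly when the analogous statement fails in dimension three.

\begin{theorem}\label{tarea}
Let $K$ be a three-dimensional branch with reduced weighted surface $\cS$, and let $\mu=\min_v(\sigma_v+\omega_v)$. If some tube joins two blocks which both attain this minimum, then $\operatorname{area}K_r\approx r^\mu|\log r|$. Otherwise $\operatorname{area}K_r\approx r^\mu$. Both cases occur.
\end{theorem}

\medskip
\noindent{\bf Outline of the proofs:}
A subanalytic family of uniformly bi-Lipschitz maps between links is automatically bi-Lipschitz in the radial direction too. So Theorem \ref{tnormal} is a statement about the surfaces $K_r$. After a bi-Lipschitz change of coordinates, $K_r$ becomes a surface folded over a plane along finitely many Lipschitz graphs. We mark finitely many points on these graphs and group them into clusters according to their mutual distances. This cuts the plane into rings and perforated squares. Tubes appear over the rings, and blocks over the perforated squares (Section \ref{seclink}). The gluing lemmas used here are proved in Section \ref{secbasic}.

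In Theorem \ref{tclass} the quasi-isometry need not be subanalytic or map links to links. We therefore characterize the functions $w$ and $s$ intrinsically (Section \ref{secinv}): they are the radii of the largest ball and of the largest flat solid torus that embed with bounded distortion around a point. This is where reducedness enters. The weighted surface is then recovered from the pair $(\log s,\log w)/\log r$. Section \ref{secreal} gives the realization, and Section \ref{secarea} the area.

\medskip
\noindent{\bf Further remarks and related work:}
For real surfaces the classification is known also for non-isolated singularities \cite{Bi1}, in o-minimal settings \cite{Bi2}, and globally \cite{FS}. For normal complex surfaces it is due to Birbrair, Neumann and Pichon \cite{BNP}, and Cherik \cite{Ch} has extended it to non-isolated complex surface singularities. The idea of decomposing a link into pieces labelled by rates, and then amalgamating pieces until the decomposition is canonical, is taken from \cite{Bi1} and \cite{BNP}.

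For real threefolds there are descriptions of the metric which depend on choices. These are Valette's Lipschitz triangulations \cite{Va1}, valid in every dimension, and the local monomial forms on a resolution obtained by Belotto da Silva, Bierstone, Grandjean and Milman \cite{BBGM}. There are also homological invariants \cite{BB,FHPS}. Mosca \cite[Proposition 7.5]{Mo} distinguishes two members of the first family of examples above. We know of no earlier complete invariant in real dimension three.

Our proof relies on Valette's regular vector theorem \cite{Va3}. The passage from links to germs is an intrinsic version of his result in \cite{Va2}, and the parametrization of tubes by normalized arc length follows \cite{Gr}. That logarithms occur in volumes of subanalytic families is well known \cite{CLR}.

We do not treat non-isolated singularities, and we give no three-dimensional version of the almost isometric estimate \cite[Theorem 1.2]{Gr}. Nor do we decide which weighted surfaces come from real analytic, as opposed to semialgebraic, sets.

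\section{Metric structure of the link}\label{seclink}

Here we prove Theorem \ref{tnormal}, using the lemmas of the next section.

{\em Definable} means globally subanalytic. We use cell decomposition and definable choice \cite{vdD}. We also use Puiseux expansions: a positive definable function of $r$ is $\approx r^q$ near $0$ for some rational $q$, and a definable function which is $O(r)$ has bounded derivative near $0$.

A {\em family} is a definable family indexed by $r\in(0,\eps)$. We decrease $\eps$ whenever necessary and often omit the index $r$. An {\em equivalence} is a family of homeomorphisms which change the lengths of definable curves by a factor bounded independently of $r$. This condition can be checked on the members of a finite closed definable cover.

Let $K$ be a branch. Every definable arc $\gamma(r)\in K_r$ has $|\gamma'|\to1$. By definable choice, the gradient of $r=|x|$ on $K$ therefore has length tending to $1$. So $K_r$ is a closed connected $C^1$ manifold, and the intrinsic distance to $0$ is $\approx r$.

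\begin{prop}\label{pradial}
Let each of $X$ and $Y$ be a branch, a horn or a model. An equivalence $h_r:X_r\to Y_r$ between the level sets of $r$ defines a quasi-isometry of germs $X\to Y$.
\end{prop}

The proof is given in Section \ref{secbasic}. We need two further results from the literature.

\smallskip
\noindent{\em Regular vector theorem} (\cite[Theorem 2.2]{Va3}, see also \cite[\S3.1]{Va4}). Let $A_r\subset\R^n$ be a family of sets with empty interior. There is a family of uniformly bi-Lipschitz homeomorphisms of $\R^n$ which maps $A_r$ into the union of the graphs of finitely many families of uniformly Lipschitz functions $\R^{n-1}\to\R$.

\smallskip
\noindent{\em Preparation theorem} (\cite{Pa,LR}). Let $u_r:\R\to[0,\infty)$ be a family of functions. Then $\R$ is cut by finitely many definable points into intervals, on each of which $u_r\equiv0$ or $u_r(x)\approx r^\alpha|x-a(r)|^\beta$, with $a$ definable and $\alpha,\beta$ rational.

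\smallskip
From now on $\dim K=3$. Let $\pi:\R^N\to\R^2$ be the projection to the first two coordinates $(x,y)$.

\begin{lemma}\label{lfold}
There is a family of uniformly bi-Lipschitz homeomorphisms of $\R^N$ taking $K_r$ to a surface $L$ contained in finitely many uniformly Lipschitz graphs over $\R^2$. Moreover, there are families of $\frac14$-Lipschitz functions $f_1\le\dots\le f_m$ on $\R$ and of numbers $a_1<\dots<a_k$ with the following properties. Here $I$ is any component of $\R\setminus\{a_1,\dots,a_k\}$.
\begin{enumerate}
\item[(a)] Over a connected set which avoids the graphs of the $f_j$, the surface $L$ is a disjoint union of uniformly Lipschitz graphs, called sheets.
\item[(b)] Over the arc $\{y=f_j(x),\ x\in I\}$, the surface $L$ is a disjoint union of lifts of this arc. Each lift bounds exactly two of the sheets over the two adjacent bands.
\item[(c)] On $I$, either $f_{j+1}=f_j$ or $f_{j+1}-f_j\approx r^\alpha|x-a_i|^\beta$ for some $i$ and some rational $\alpha,\beta$.
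\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the surface lies in finitely many uniformly Lipschitz graphs over $\R^n$, with $n>2$; this is trivially so for $n=N$. Its projection to $\R^n$ has empty interior. Apply the regular vector theorem to this projection, and extend the homeomorphisms by the identity in the other coordinates. The surface now lies in Lipschitz graphs over $\R^{n-1}$. Repeating this, we reach graphs of maps $\xi_\nu:\R^2\to\R^{N-2}$.

Choose a cell decomposition of $\R^2$ such that, over each open cell, any two $\xi_\nu$ agree everywhere or nowhere, and each graph lies in the surface or misses it. Apply the regular vector theorem once more, to the complement of the open cells. Order the resulting functions pointwise and rescale $y$. This gives the $f_j$ and (a).

Choose the $a_i$ to include the division points and centers given by the preparation theorem for all $f_{j+1}-f_j$. This gives (c). Add further points so that over each arc any two $\xi_\nu$ agree everywhere or nowhere. Since $L$ is a closed surface, it is the closure of the sheets in (a). Near an interior point of a lifted arc it is thus a union of half discs glued along the arc, and there must be exactly two of them. This gives (b).
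\end{proof}

In particular, $\pi$ changes lengths of curves in $L$ by a bounded factor.

\begin{prop}\label{plink}
The family $K_r$ is equivalent to $(\Sigma,g_r)$ for some weighted surface.
\end{prop}

\begin{proof}
{\em Step 1: Clusters.} We use the maximum norm in $\R^2$, and write $Q(z,s)$ for the closed square of radius $s$ about $z$. Let $F$ be the set of all points $(a_i,f_j(a_i))$. Distinct points of $F$ satisfy $\|z-z'\|\approx r^{q(z,z')}$; put $q(z,z)=\infty$. A {\em cluster} is a set of the form $\{z'\in F:q(z,z')\ge q\}$ with $z\in F$. Two clusters are disjoint or nested.

For a cluster $c$ with more than one point, let $q_c$ be the minimum of $q$ on $c\times c$ and let $\ell_c=r^{q_c}$. The maximal proper subclusters of $c$, its {\em children}, partition it. For a one-point cluster put $\ell_c=0$. If $c'$ is a child of $c$, then $\ell_{c'}=o(\ell_c)$.

Fix $C_0\ge1$ such that, for all $c$, we have $\diam c\le C_0\ell_c$ and every child of $c$ has distance at least $\ell_c/C_0$ from the rest of $F$. Put
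$$\Lambda=4C_0,\qquad \delta=1/(8C_0).$$
Let $z_c=(x_c,y_c)$ be a point of $c$ with smallest abscissa. We say that $f_j$ {\em passes through} $c$ if the point $(x_c,f_j(x_c))$ of $F$ lies in $c$. At least one $f_j$ does. For such an $f_j$ the Lipschitz bound gives
\begin{equation}\label{eqpass}
|f_j(x)-y_c|\le s/2\quad\text{ if } |x-x_c|\le s \text{ and } s\ge\Lambda\ell_c .
\end{equation}

Let $c'$ be a child of $c$. If $f_j$ does not pass through $c'$, then $|f_j(x_{c'})-y_{c'}|\ge8\delta\ell_c$, so its graph misses $Q(z_{c'},\delta\ell_c)$. Moreover, for each $i$,
\begin{equation}\label{eqcrit}
a_i\text{ is the abscissa of a point of }c',\quad\text{or}\quad |a_i-x_{c'}|\ge 8\delta\ell_c .
\end{equation}
Indeed, suppose the inequality fails, and let $f_j$ pass through $c'$. Then $(a_i,f_j(a_i))$ has distance less than $\ell_c/C_0$ from $z_{c'}$, so it lies in $c'$. It follows from \eqref{eqcrit} and the choice of the base points that two children $c',c''$ of $c$ satisfy
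\begin{equation}\label{eqalign}
x_{c'}=x_{c''}\quad\text{or}\quad|x_{c'}-x_{c''}|\ge8\delta\ell_c .
\end{equation}

Define the {\em perforated square} of $c$ and the {\em ring} of its child $c'$ by
\begin{align*}
P_c&=Q(z_c,\Lambda\ell_c)\setminus\bigcup_{c''\text{ child of }c}\operatorname{int}Q(z_{c''},\delta\ell_c),\\
A_{c'}&=\{z:\ \Lambda\ell_{c'}\le\|z-z_{c'}\|\le\delta\ell_c\}.
\end{align*}
The removed squares, or {\em holes}, are disjoint and lie in $Q(z_c,\Lambda\ell_c/2)$. These sets tile $Q(z_F,\Lambda\ell_F)$. As $L$ is compact, it has no sheets over unbounded bands. So $\pi(L)$ lies in $\{a_1\le x\le a_k,\ f_1\le y\le f_m\}$, and by \eqref{eqpass} in the interior of $Q(z_F,\Lambda\ell_F)$.

\smallskip
{\em Step 2: Rings.} On $A_{c'}$ let $s=\|z-z_{c'}\|$. If $c'$ is one point, we omit that point for the moment. Only graphs passing through $c'$ meet the ring. By \eqref{eqpass} they meet it in the arcs $s\mapsto(x_{c'}\pm s,f_j(x_{c'}\pm s))$, and by \eqref{eqcrit} each such arc lies over a single interval $I$.

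These arcs cut the ring into strips. We parametrize each strip by $s$ and by arc length along the curves $s=\mathrm{const}$. It is then equivalent to $\{0\le y\le u(s)\}$ with $u$ uniformly Lipschitz. For the top and bottom strips, $3s\le u\le5s$. For the others, $u=(f_{j+1}-f_j)(x_{c'}\pm s)\le s$. By \eqref{eqcrit}, on the whole ring either $|x_{c'}\pm s-a_i|\approx s$ or $|x_{c'}\pm s-a_i|\approx|x_{c'}-a_i|$. So (c) shows that each $u$ is comparable to a monomial $r^\alpha s^\beta$.

By (a) and (b), every component of $L$ over the ring is a closed chain of such strips. By Lemma \ref{lchain} it is equivalent to a cylinder with metric
\begin{equation}\label{eqring}
ds^2+w^2d\theta^2,\qquad w=\max_\nu r^{\alpha_\nu}s^{\beta_\nu}\lesssim s .
\end{equation}
At $s=r^\sigma$ we have $w=r^{\omega(\sigma)}$, where $\omega(\sigma)=\min_\nu(\alpha_\nu+\beta_\nu\sigma)$. This function is piecewise linear with rational break points, and $\omega(\sigma)\ge\sigma$ in the range considered.

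Suppose $c'$ has several points. For each break point $\sigma\in(q_c,q_{c'})$, declare $\{r^\sigma\le s\le2r^\sigma\}$ a block with weights $(\sigma,\omega(\sigma))$. The remaining parts become tubes \eqref{eqtube} after affine changes of $s$, which alter $s$ and $ds$ by bounded factors.

Suppose $c'$ is one point. The closure of the cylinder adds one point of $L$, and different cylinders add different points because $L$ is a surface. Choose a rational $q>q_c$ beyond all break points, so that $w=r^\alpha s^\beta$ for $s\le r^q$. The intrinsic ball of small radius $s$ about the added point has area $\approx r^\alpha s^{\beta+1}$. But $L$ is equivalent to the $C^1$ surface $K_r$. So for fixed $r$ and $s\to0$ this area is $\approx s^2$, with constants independent of $r$. Hence $\beta=1$ and $\alpha=0$. Thus $\{s\le r^q\}$ is equivalent to a flat disc of radius $r^q$. We declare it a block with weights $(q,q)$ and treat the rest of the cylinder as before.

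\smallskip
{\em Step 3: Perforated squares.} Write $\ell=\ell_c$. Cut $Q(z_c,\Lambda\ell)$ along the lines $x=x_{c'}\pm\delta\ell$, for the children $c'$ of $c$. By \eqref{eqalign} this gives columns of width $\approx\ell$. They are alternately {\em free}, meaning that they contain no hole, and {\em occupied} by holes which fill their full width.

A graph which meets $Q(z_c,\Lambda\ell)$ passes through $c$. At the central abscissa of an occupied column it therefore contains a point of $c$. By \eqref{eqalign} this point belongs to a child whose hole lies in that column. By \eqref{eqpass} the graph crosses the column inside the middle half of that hole. So the part of $P_c$ in an occupied column consists of rectangles with sides $\approx\ell$ which meet no graph. Over them, $L$ consists of disjoint copies of these rectangles.

Now consider a free column. By \eqref{eqcrit}, applied to $c$ if $c\ne F$, each $a_i$ is either an abscissa of $c$ or at distance $\gg\ell$. In both cases its distance from the column is $\gtrsim\ell$. By (c), the graphs therefore cut the column into strips, each of width comparable to a fixed power of $r$. The top and bottom strips have width $\approx\ell$. Every component of $L$ over the column is a chain of these strips, of total width $\approx r^\omega$ with $\omega\ge q_c$. The chain is either closed or ends over the horizontal sides of the column. We apply Lemma \ref{lchain} to it.

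If $\omega>q_c$, the chain is closed and projects to within $o(\ell)$ of one graph. Its ends lie over sides of holes or of the outer square, so it is a whole component of $L\cap\pi^{-1}(P_c)$. It is a thin block with weights $(q_c,\omega)$.

If $\omega=q_c$, the chain is equivalent to a square or a cylinder of size $\ell$. On its two end curves, mark the points lying over corners of holes or corners of the column. An end curve runs vertically and can turn only over a graph, and the graphs stay at distance at least $\delta\ell/2$ from these corners. So distinct marked points are $\gtrsim\ell$ apart along the curve. The rectangles over the occupied columns are attached along arcs between consecutive marked points. Cut each cylinder into two squares along two lines $\theta=\mathrm{const}$ which avoid the limits, as $r\to0$, of the marked points. Mark the new corners, also on the adjacent rectangles.

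Lemma \ref{lpoly} now shows that each remaining component of $L\cap\pi^{-1}(P_c)$ is equivalent to a fixed piecewise flat complex, scaled by $\ell$. This complex is a compact surface, since the rest of $L$ is attached to it along disjoint cylinders. It is a thick block with weights $(q_c,q_c)$.

\smallskip
{\em Step 4: Assembly.} Every block over $P_c$ has diameter $\gtrsim\ell_c$ in $\R^N$, whereas $\diam L\lesssim r$. So $q_c\ge1$ whenever such a block exists. Every other block lies in a cylinder attached to one of these, and has larger $\sigma$. Where a cylinder \eqref{eqring} meets a block over a perforated square, their values of $\sigma$ agree by construction. Their values of $\omega$ agree because both give the length of the common circle. We have thus obtained a weighted surface. By Lemma \ref{lcollar}, the equivalences on the pieces can be adjusted so that they fit together.
\end{proof}

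\begin{lemma}\label{lreduce}
Every family $(\Sigma,g_r)$ is equivalent to the family of a reduced weighted surface.
\end{lemma}

\begin{proof}
We show that a block $\Sigma_v$ of one of the three kinds can be removed. The number of blocks decreases each time, so the process ends. Gluing maps are adjusted by Lemma \ref{lcollar}. Note that a thick annulus is equivalent to the flat cylinder given by the formula for thin blocks.

(R1) The width is the same monomial on both tubes. After a piecewise affine change of $s$, the two tubes and $\Sigma_v$ form a single tube.

(R2) Let $\Sigma_u,\Sigma_{u'}$ be the neighbors of $\Sigma_v$, with $\sigma_u\le\sigma_{u'}$. They are thin annuli, since $\omega_u=\omega_{u'}=\omega_v\ge\sigma_v>\sigma_{u'}$. The two tubes and $\Sigma_v$ form a flat cylinder of circumference $r^{\omega_v}$ and length $\approx r^{\sigma_u}$. If $\sigma_u<\sigma_{u'}$, this is a tube of slope $0$ from $\Sigma_u$ to $\Sigma_{u'}$. If $\sigma_u=\sigma_{u'}$, we merge it with $\Sigma_u$ and $\Sigma_{u'}$ into one thin block. This block is a torus or Klein bottle if $u=u'$.

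(R3) The neighbor $\Sigma_u$ is thick, and $w=s$ on the tube. The tube and $\Sigma_v$ are together equivalent to a flat disc of radius $r^{\sigma_u}$, which we add to $\Sigma_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tnormal}]
A path between different branches passes through $0$, so it suffices to treat one branch $K$. If $\dim K=3$, combine Propositions \ref{pradial} and \ref{plink} with Lemma \ref{lreduce}.

If $\dim K=2$, cut $K_r$ definably into arcs, each a uniformly Lipschitz graph over an interval of a coordinate axis. Concatenating these intervals gives an equivalence with a circle of length $\approx r^\gamma$, where $\gamma\ge1$ is rational. Proposition \ref{pradial} applies again.

If $\dim K=1$, parametrize $K$ by $r$.
\end{proof}

\section{Basics on equivalences}\label{secbasic}

Let $u_1,\dots,u_n$ be families of positive, uniformly Lipschitz functions on a family of intervals $J$. Consider the strips $\{(s,y):s\in J,\ 0\le y\le u_i(s)\}$. Gluing the top of each strip to the bottom of the next, preserving $s$, gives an {\em open chain}. If the last strip is also glued to the first, we get a {\em closed chain}. The map $y\mapsto u_i(s)-y$ is an equivalence, so it does not matter which side of a strip is called its top.

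\begin{lemma}\label{lchain}
Let $w\approx\sum u_i$. An open chain is equivalent to $J\times[0,1]$, and a closed chain to $J\times S^1$, with the metric $ds^2+w^2d\theta^2$. The equivalence preserves $s$, and $\theta$ is normalized arc length on the curves $s=\mathrm{const}$.
\end{lemma}

\begin{proof}
We may take $w=\sum u_i$. On the $i$th strip put $\theta=(u_1+\dots+u_{i-1}+y)/w$. Then $w\,d\theta=dy+O(1)\,ds$, so $ds^2+w^2d\theta^2\approx ds^2+dy^2$.
\end{proof}

A {\em polygon of size $\ell$} is a family of discs equivalent to $[0,\ell]^2$, with at least three marked boundary points at mutual distances $\approx\ell$. Its {\em sides} are the arcs between consecutive marked points.

\begin{lemma}\label{lpoly}
A family obtained from finitely many polygons of size $\ell$ by gluing pairs of sides through equivalences is equivalent to a fixed piecewise flat complex scaled by $\ell$.
\end{lemma}

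\begin{proof}
Rescale to $\ell=1$. The pattern of the gluing is constant for small $r$. Choose an equivalence from $[0,1]$ to each edge of the complex. For each polygon these maps give a uniformly bi-Lipschitz map from the boundary of a regular polygon with unit sides to the boundary of the unit square. Its radial extension from the centers is definable and uniformly bi-Lipschitz. The extensions agree along glued sides.
\end{proof}

\begin{lemma}\label{lcollar}
Give $[0,\ell]\times S^1$ the metric $ds^2+a^2d\theta^2$, where $a\lesssim\ell$. Every orientation preserving self-equivalence $\phi$ of the circle $s=0$ extends to a self-equivalence of the cylinder which is the identity on $s=\ell$.
\end{lemma}

\begin{proof}
Lift $\phi$ to $\tilde\phi:\R\to\R$ with $0\le\tilde\phi(0)<1$, and take
$$(s,\theta)\mapsto\bigl(s,\ (1-s/\ell)\tilde\phi(\theta)+(s/\ell)\theta\bigr).$$
In orthonormal frames the differential is triangular, with diagonal entries $\approx1$ and remaining entry $O(a/\ell)$.
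\end{proof}

Because $w\le s$, every tube has such a collar at both ends. So a gluing map matters only through its effect on orientations. Homeomorphic compact surfaces are piecewise linearly homeomorphic, with the same effect on the oriented boundary circles. On an annulus this effect is realized by a map that sends $t$ to $t$ or $1-t$ and $\theta$ to $\pm\theta$. It follows that
\begin{equation}\label{eqiso}
\text{isomorphic weighted surfaces have equivalent families }(\Sigma,g_r),
\end{equation}
whatever choices are made in defining $g_r$.

\begin{proof}[Proof of Proposition \ref{pradial}]
The map $h$ is definable and continuous on each compact level set. After decreasing $\eps$, it and its inverse are continuous \cite[Chapter 6, \S2]{vdD}. They extend continuously to the tips.

Up to a nowhere dense set and a bounded change of metric, each of $X$ and $Y$ is a finite union of definable $C^1$ submanifolds of a cone $\{(r,y):|y|\le Cr\}$, with the Euclidean metric. For a branch, use $x\mapsto(|x|,x)$. For a horn, use $(r,r^\gamma\theta)$ with $0<\theta<1$. For a model, use $(r,r^{\sigma_v}z)$ with $z$ in a triangle of a thick block, $(r,r^{\sigma_v}t,r^{\omega_v}\theta)$ on a thin block, and $(r,s,w\theta)$ on a tube. The metrics are comparable because all weights are at least $1$ and $w$ has bounded derivatives. After removing a further nowhere dense set, $h$ is a $C^1$ map between such submanifolds.

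Suppose $\|dh\|$ is unbounded as $r\to0$. Then there is a definable arc $\gamma(r)\in X_r$ along which $\|dh\|\to\infty$. Both $\gamma$ and $h\circ\gamma$ are $O(r)$, so their derivatives are bounded. A unit tangent vector $\xi$ at $\gamma(r)$ can be written as $dr(\xi)\gamma'+\xi_0$, where $\xi_0$ is tangent to $X_r$ and bounded. Hence
$$dh(\xi)=dr(\xi)(h\circ\gamma)'+dh_r(\xi_0)$$
is bounded, a contradiction.

Distances are approximated, up to a bounded factor, by lengths of paths which meet the removed set in finitely many points. So $h$ is Lipschitz. The same argument applies to $h^{-1}$.
\end{proof}

\section{Invariance of the weighted surface}\label{secinv}

In this section we prove Theorem \ref{tclass}(i) and Corollary \ref{cclass}.

Let $M=M(\cS)$, and let $M^*$ be the complement of the tip. Extend $s$ and $w$ from the tubes to continuous functions on $M^*$ by putting $s=r^{\sigma_v}$ and $w=r^{\omega_v}$ on $\Sigma_v$. Write $S^1_a$ for the circle of length $a$. The following facts hold for small $r$, with constants depending only on $\cS$.

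\begin{enumerate}
\item[(M1)] The distance to the tip is $\approx r$. The {\em shell} $\{r_0/2\le r\le2r_0\}$ is uniformly quasi-isometric to the product of $[r_0/2,2r_0]$ with $(\Sigma,g_{r_0})$, and $s,w$ change by bounded factors along the first factor.
\item[(M2)] There is $c_0>0$ such that every $x$ with $w(x)\le c_0s(x)$ lies on the middle circle of an annulus in its level set which is uniformly quasi-isometric to $(-s(x)/4,s(x)/4)\times S^1_{w(x)}$. Every $x$ is the center of a disc in its level set which is uniformly quasi-isometric to a Euclidean disc of radius $\approx w(x)$.
\item[(M3)] For every $x$ there is a peak $\Sigma_v$ in the level set of $x$, contained in the ball $B(x,Cs(x))$, with $r^{\sigma_v}\le s(x)$.
\end{enumerate}

Fact (M1) is immediate in the coordinate $t$. For (M2), note that $w\approx s$ within distance $s/4$ of a thick block. Elsewhere, the points within $s(x)/4$ of $x$ in the axial direction form a cylinder on which $w\approx w(x)$. This gives the annulus, and also the disc at such points. Near a thick block, rescaling by $w(x)$ gives a fixed surface up to bounded distortion, which gives the disc there. For (M3), follow tubes in the direction of decreasing $s$ as long as possible.

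For a peak $\Sigma_v$ and a constant $A\ge2$, let $N_A$ be the union of $\Sigma_v$ with the parts $\{s\le Ar^{\sigma_v}\}$ of the adjacent tubes. For small $r$ it deformation retracts to $\Sigma_v$ and has diameter $\lesssim Ar^{\sigma_v}$. It contains all points of its level set within distance $(A-1)r^{\sigma_v}$ of $\Sigma_v$.

A {\em $\lambda$-chart of radius $\rho$ at $x$} is a continuous injection $\phi$ into $M^*$ which changes lengths of curves by a factor at most $\lambda$. Its domain is either the open ball $B^3(\rho)$ or a solid torus $B^2(\rho)\times S^1_a$ with $0<a\le\rho$. It maps the center of the ball, or a point of the core circle, to $x$. Let $R_\lambda(x)$ be the supremum of the radii of ball charts at $x$, and $T_\lambda(x)$ that of solid torus charts.

By invariance of domain, a chart is a homeomorphism onto an open set. A path from $x$ of length less than $\rho/\lambda$ lifts through it, because any partial lift stays in a compact part of the domain. Therefore
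\begin{equation}\label{eqlift}
B(x,\rho/\lambda)\subset\operatorname{im}\phi,\qquad\text{and hence}\qquad\rho\lesssim\lambda r(x).
\end{equation}

\begin{prop}\label{pradii}
Let $\cS$ be reduced. For every sufficiently large $\lambda$ we have $R_\lambda\approx w$ and $T_\lambda\approx s$ near the tip, with constants depending on $\lambda$.
\end{prop}

\begin{proof}
{\em Lower bounds.} By (M1) and (M2) we have $R_\lambda\gtrsim w$. If $w/s$ is sufficiently small at $x$, the product of the annulus in (M2) with a radial interval gives $T_\lambda(x)\gtrsim s(x)$. Otherwise $w(x)\approx s(x)$, and we place a solid torus of revolution inside a ball chart.

For the upper bounds, implied constants may depend on $\lambda$. We choose $A$ large in terms of $\lambda$, then $A'$ large in terms of $A$, and finally $r$ small.

\smallskip
{\em Upper bound for $R_\lambda$.} Suppose there is a ball chart at $x$ of radius $\rho\ge A'w(x)$. By \eqref{eqlift}, $w(x)\lesssim r/A'$. So the sets used below lie in a shell.

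Let $Z\subset B(x,\rho/8\lambda)$ be compact of diameter $D>0$, and let $z\in Z$. By path lifting, $\phi^{-1}(Z)$ lies in the Euclidean ball of radius $\lambda D$ about $\phi^{-1}(z)$, and this ball lies in the domain of $\phi$. Hence
\begin{equation}\label{eqcontr}
Z\text{ is contractible in }B(z,2\lambda^2D).
\end{equation}

No point $y$ with $s(y)\ge Aw(y)$ can lie, together with its circle from (M2), in $B(x,\rho/8\lambda)$. Indeed, this circle has diameter $\lesssim w(y)$. The ball in \eqref{eqcontr} therefore projects into the annulus of (M2), where the circle is not contractible.

In particular $s(x)<Aw(x)$. The peak given by (M3) then has $r^{\sigma_v}\le Aw(x)$ and lies within distance $CAw(x)$ of $x$. If $\Sigma_v$ is not a disc, then $Z=\Sigma_v$ violates \eqref{eqcontr}: the ball projects into $N_A$, and $\Sigma_v$ is not contractible.

If $\Sigma_v$ is a disc, it is thick. The inequality $w\le s$ shows that its tube has slope $b\le1$, and $b\ne1$ because (R3) is excluded. On this tube $s/w=(s/r^{\sigma_v})^{1-b}$. So the points with $s=A^{1/(1-b)}r^{\sigma_v}$ satisfy $s=Aw$, and they lie in $B(x,\rho/8\lambda)$ when $A'$ is large. This was excluded above.

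\smallskip
{\em Upper bound for $T_\lambda$.} Suppose there is a chart $\phi:B^2(\rho)\times S^1_a\to M^*$ at $x$ with $\rho\ge A's(x)$. We first show that
\begin{equation}\label{eqconst}
w\approx a\quad\text{on }B(x,\rho/2\lambda).
\end{equation}
At each point $y$ of this ball, $\phi$ provides a ball chart of radius $a/2$. So $a\lesssim w(y)$ by the bound just proved. In particular $a\lesssim s(x)\le\rho/A'$.

The loop $\phi(\{\mathrm{pt}\}\times S^1_a)$ through $y$ has length at most $\lambda a$, and it is not contractible in $\operatorname{im}\phi$. If $w(y)/a$ were large, the loop would lie in a ball chart at $y$ and contract within $B(y,2\lambda^3a)$. By \eqref{eqlift} this ball is contained in $\operatorname{im}\phi$. This proves \eqref{eqconst}.

Let $\Sigma_v$ be the peak given by (M3). Let $U$ be the product of $N_A$ with the radial interval of radius $Ar^{\sigma_v}$ about $r(x)$. For large $A'$, the set $U$ lies in a shell and in $B(x,\rho/2\lambda)$. On the part of an adjacent tube of slope $b$ that lies in $N_A$, the function $w$ varies by the factor $A^{|b|}$. By \eqref{eqconst}, all adjacent tubes therefore have slope $0$.

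If there are no tubes, the closed surface $\Sigma$ lies in the solid torus $\operatorname{im}\phi$. This is impossible, since $\Sigma$ is nonzero in $H_2(M^*;\Z/2)$.

So $\Sigma_v$ has boundary. It is not an annulus, because (R2) is excluded. Hence it is thick, and $\diam\Sigma_v\lesssim r^{\sigma_v}\approx a$. It is therefore contained in a solid torus $E=\phi(B'\times S^1_a)$, where $B'$ is a disc of radius $\lesssim a$. For large $A$ we get
$$\Sigma_v\subset E\subset U\subset\operatorname{im}\phi .$$
The inclusions $\Sigma_v\subset U$ and $E\subset\operatorname{im}\phi$ are homotopy equivalences. So $\pi_1(E)\to\pi_1(U)$ is both surjective and injective, and $\pi_1(\Sigma_v)\cong\Z$. Also $U$ is orientable, being contained in a solid torus. Thus $\Sigma_v$ is an annulus, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tclass}(i)]
Isomorphic weighted surfaces have quasi-isometric models by \eqref{eqiso} and Proposition \ref{pradial}. Conversely, let $h:M\to M'$ be a quasi-isometry of germs with constant $\kappa$. Objects belonging to $M'$ are marked by a prime. Near the tips, $h$ and $h^{-1}$ take $\lambda$-charts to $\kappa\lambda$-charts. So Proposition \ref{pradii} and (M1) give
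\begin{equation}\label{eqinv}
r'\circ h\approx r,\qquad s'\circ h\approx s,\qquad w'\circ h\approx w .
\end{equation}

{\em The graph.} Let $\Gamma$ be the graph with a vertex for each block and an edge for each tube. Let $P:\Gamma\to\R^2$ be linear on the edges, with $P(v)=(\sigma_v,\omega_v)$. By (W2), $P$ is injective on each edge. There is a continuous map $p:M^*\to\Gamma$, taking blocks to vertices and tubes to edges, such that
$$P\circ p=\left(\frac{\log s}{\log r},\frac{\log w}{\log r}\right).$$
By \eqref{eqinv},
\begin{equation}\label{eqclose}
|P'\circ p'\circ h-P\circ p|\lesssim1/|\log r| .
\end{equation}

For $y\in\Gamma$ let $\Sigma_y$ be the corresponding block if $y$ is a vertex, and an annulus otherwise. For small $\delta$, the preimage under $P$ of the open $\delta$-disc about $P(y)$ is a disjoint union of stars, one about each point of $P^{-1}(P(y))$. Let $\Gamma(y,\delta)$ be the star about $y$, and put
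$$U(y,\delta,\eps)=p^{-1}(\Gamma(y,\delta))\cap\{r<\eps\}.$$
Using $\log s/\log r$ as a coordinate on the tubes, we see that this set is homeomorphic to $(0,\eps)\times\operatorname{int}\Sigma_y$. The inclusions obtained by decreasing $\delta$ or $\eps$ are homotopy equivalences.

By \eqref{eqclose} and connectedness, for $\eps$ small in terms of $\delta$,
\begin{equation}\label{eqnest}
h(U(y,\delta,\eps))\subset U'(\eta(y),2\delta,C\eps)
\end{equation}
for a unique $\eta(y)\in\Gamma'$ with $P'(\eta(y))=P(y)$. Since the sets are nested, $\eta(y)$ does not depend on $\delta$ or $\eps$. The same construction for $h^{-1}$ gives an inverse of $\eta$. Also, \eqref{eqnest} shows that $\eta$ maps $\Gamma(y,\delta)$ into the closure of $\Gamma'(\eta(y),2\delta)$. So $\eta$ is a homeomorphism with $P'\circ\eta=P$.

\smallskip
{\em The blocks.} Compose \eqref{eqnest} with its analogue for $h^{-1}$, in both orders. The composites are inclusions and hence homotopy equivalences. So $\Sigma_y$ and $\Sigma'_{\eta(y)}$ are homotopy equivalent. They are both orientable or both non-orientable, since each of the two $3$-manifolds embeds in one homeomorphic to the other. They have the same number of boundary circles, namely the valence of $y$. Hence they are homeomorphic.

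Since (R1) is excluded, $y$ fails to be a vertex exactly when $\Sigma_y$ is an annulus and $P$ maps a neighborhood of $y$ injectively into a line. Thus $\eta$ is an isomorphism of graphs which preserves the weights and the topological types of the blocks.

\smallskip
{\em The gluing.} Orient each orientable block $\Sigma_v$. Together with $\partial/\partial r$ this orients $U(v,\delta,\eps)$, and through $h$ it orients $\Sigma'_{\eta(v)}$. Let $e$ be an edge between two orientable blocks, and let $J$ be a compact interval in its interior which meets the stars about both ends. For small $\eps$, the map $h$ embeds $p^{-1}(J)\cap\{r<\eps\}$ in the part of $M'$ over the interior of $\eta(e)$. Therefore the orientations of the two blocks agree across $e$ if and only if those of their images agree across $\eta(e)$.

Choose homeomorphisms $\Sigma_v\to\Sigma'_{\eta(v)}$ which match the boundary circles as $\eta$ prescribes, and which preserve orientation on the orientable blocks. They extend over every tube between orientable blocks. On a non-orientable block, the direction of any one boundary circle can be reversed by sliding it around a one-sided loop. So we can arrange that they extend over the other tubes too. The result is an isomorphism $\cS\to\cS'$.
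\end{proof}

\begin{proof}[Proof of Corollary \ref{cclass}]
A quasi-isometry of germs permutes the branches and preserves their dimensions. The exponent of a horn is invariant, because the ball of radius $r$ about the tip has area $\approx r^{\gamma+1}$. Three-dimensional branches are covered by Theorem \ref{tclass}(i). Conversely, if the invariants agree, compose the maps given by Theorem \ref{tnormal} and \eqref{eqiso}. All of them are definable and preserve $r$.
\end{proof}

\section{Realization}\label{secreal}

Here we prove Theorem \ref{tclass}(ii). We now regard $\theta$ as a point of the unit circle in $\C$, and we use smooth metrics on the thick blocks. These changes are bi-Lipschitz and independent of $r$, so they do not affect the quasi-isometry type.

If $\Sigma$ is a single thin block with weights $(\sigma,\omega)$, let $\zeta$ and $\theta$ run over the unit circle and use
$$(r,\ r^\sigma\zeta,\ r^\omega\theta)\qquad\text{or}\qquad
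(r,\ r^\sigma\zeta^2,\ r^\omega\operatorname{Re}\theta,\ r^\omega\zeta\operatorname{Im}\theta).$$
The first map gives the torus. The second identifies $(\zeta,\theta)$ with $(-\zeta,\bar\theta)$ and gives the Klein bottle.

In all other cases, enlarge each block to a surface $\widehat\Sigma_v$ by adding collars $[1,4]\times S^1$ with coordinates $(\tau,\theta)$. For a thick block, choose a semialgebraic $C^1$ structure on $\widehat\Sigma_v$ compatible with the collars, and a semialgebraic $C^1$ embedding $\iota_v$ in a Euclidean space. For a thin block, extend $t$ affinely over the collars.

Identify each collar with the end of the adjacent tube, by $s=\tau r^{\sigma_v}$ or $s=r^{\sigma_v}/\tau$ as appropriate. This makes $M^*$ a semialgebraic $C^1$ manifold. On $(0,\eps)\times\widehat\Sigma_v$ its metric is comparable to the one given by the formula for the block.

Let $\chi_v$ be a semialgebraic $C^1$ cutoff which depends only on $\tau$ on the collars. We require $\chi_v=1$ on the block and for $\tau\le2$, $0\le\chi_v<1$ for $\tau>2$, and $\chi_v=0$ for $\tau\ge3$ and outside $\widehat\Sigma_v$. For a tube $e$, let $\chi_e$ be such a cutoff which equals $1$ on the part of $e$ outside the collar regions $\tau<2$, and which vanishes for $\tau\le3/2$ and outside $e$. Put
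$$
\Psi_v=\begin{cases}\chi_v\cdot(r^{\sigma_v},\ r^{\sigma_v}\iota_v)&\text{if $\Sigma_v$ is thick},\\
\chi_v\cdot(r^{\sigma_v},\ r^{\sigma_v}t,\ r^{\omega_v}\theta)&\text{if $\Sigma_v$ is thin},\end{cases}
\qquad\Psi_e=\chi_e\cdot(s,\ w\theta).
$$
Let $\Psi=(r,(\Psi_v)_v,(\Psi_e)_e)$. It is a semialgebraic $C^1$ map with $|\Psi|\approx r$.

The cutoffs have gradients $O(1/s)$. They multiply maps of size $O(s)$ whose differentials are bounded. So $d\Psi$ is bounded. At every point one of the cutoffs attains its maximum $1$, and there $(r,\Psi_v)$ or $(r,\Psi_e)$ alone induces a metric comparable to that of $M^*$. Hence $\Psi$ is an immersion, and the metric it induces is comparable to that of the model.

Suppose $\Psi(x)=\Psi(y)$. Then $r$ and all $\chi_v$ take the same values at $x$ and $y$. If some $\chi_v$ equals $1$ there, $\Psi_v$ shows that $x=y$. Otherwise $\chi_e(x)=1$ for some tube $e$. Then $\Psi_e(y)\neq0$, so $y$ lies in the same tube, and $\chi_e(y)=1$ as well. Now $\Psi_e$ shows that $x=y$.

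Thus $\Psi$ is an injective immersion which preserves $r$ and is proper over $(0,\eps)$. Its image, together with $0$, is the required germ. \qed

\section{The area of $K_r$}\label{secarea}

We prove Theorem \ref{tarea}. By Proposition \ref{plink} and Lemma \ref{lreduce}, the area of $K_r$ is comparable to that of $(\Sigma,g_r)$. A block has area $\approx r^{\sigma_v+\omega_v}$. The tube \eqref{eqtube} has area
$$
\int_{r^{\sigma_v}}^{r^{\sigma_u}}w\,ds=
\begin{cases}
(r^{\sigma_u+\omega_u}-r^{\sigma_v+\omega_v})/(b+1)&\text{if }b\ne-1,\\
(\sigma_v-\sigma_u)\,r^{\sigma_v+\omega_v}|\log r|&\text{if }b=-1 .
\end{cases}
$$
We have $b=-1$ exactly when $\sigma_u+\omega_u=\sigma_v+\omega_v$. Summing over the pieces gives the asserted order.

A smooth point gives the case without a logarithm. For the other case, take a sphere made of an annulus with weights $(1,3)$, joined by tubes to two discs with weights $(2,2)$. This weighted surface is reduced. By Theorem \ref{tclass} it belongs to a semialgebraic threefold with an isolated singularity, and the links of this threefold have area $\approx r^4|\log r|$. \qed

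\end{document}
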